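\documentclass[reqno,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfQ}{\mathsf Q}
\newcommand{\rmD}{\mathrm D}
\newcommand{\rme}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ppi}{\boldsymbol\pi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\RCD}{\mathrm{RCD}}
\DeclareMathOperator{\dive}{div}

\title{The Aronson--B\'enilan estimate and sharp Harnack inequalities\\
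in metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Aronson--B\'enilan estimate and the associated sharp Harnack inequality for the porous medium and fast diffusion equations in every $\RCD(0,N)$ space. The constants and the range $m>(1-2/N)_+$ are the Euclidean ones. The result comes from a two-time maximum principle for weak solutions of doubly nonlinear equations, which does not require the space to be infinitesimally Hilbertian. Points of maximum are replaced by the optimal plans of an entropy-transport problem, and no second derivative of the solution is taken. As an application we obtain the optimal $L^1$--$L^\infty$ smoothing constant in terms of the asymptotic volume ratio.
\end{abstract}

\tableofcontents

\section{Introduction}

Much of the theory of the porous medium equation $\partial_t\varrho=\frac1m\Delta\varrho^m$ in $\R^N$ rests on one inequality of \textsc{Aronson--B\'enilan} \cite{AB}: if $m>(1-2/N)_+$, nonnegative solutions satisfy
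\begin{equation}\label{eq:AB}
\Delta\,\frac{\varrho^{m-1}-1}{m-1}\ge-\frac\alpha t,\qquad
\alpha=\frac N{2+N(m-1)} .
\end{equation}
Equality holds for the Barenblatt solutions, where they are positive. The case $m=1$ is the \textsc{Li--Yau} inequality \cite{LY}. \textsc{Esteban--V\'azquez} \cite{EV} treated the $p$-Laplacian, and \textsc{Auchmuty--Bao} \cite{AuB} derived the corresponding Harnack inequalities. On manifolds with Ricci curvature bounded below, estimates of this type are due to \textsc{Lu--Ni--V\'azquez--Villani} \cite{LNVV} and \textsc{Kotschwar--Ni} \cite{KN}.

In nonsmooth spaces the linear case is well understood: the Li--Yau inequality holds in $\RCD(0,N)$ spaces by the work of \textsc{Garofalo--Mondino} \cite{GM}, \textsc{Jiang} \cite{Jiang} and \textsc{Zhang--Zhu} \cite{ZZ}. Nonlinear diffusion equations are well posed in these spaces \cite{AMS}, and it is natural to ask whether \eqref{eq:AB} holds there too. To our knowledge this has remained open for every $m\neq1$. The classical proof applies the maximum principle to the Laplacian of the pressure, and so differentiates the equation twice. The semigroup proofs of the case $m=1$ use linearity.

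Here we answer the question, and we do so within the larger family of equations
\begin{equation}\label{eq:DN}
\partial_t\varrho=\dive\big(\varrho\,|\nabla F_\beta(\varrho)|^{p-2}\nabla F_\beta(\varrho)\big),
\qquad F_\beta(r):=\frac{r^\beta-1}\beta,\quad F_0(r):=\log r .
\end{equation}
Up to a constant factor this is $\partial_t\varrho=\Delta_p\varrho^m$ with $m=\beta+1/(p-1)$, when $m>0$. We assume $1<p<\infty$ and $p+N\beta(p-1)>0$, and we set
\begin{equation}\label{eq:const}
q:=\frac p{p-1},\qquad \alpha:=\frac N{p+N\beta(p-1)},\qquad \kappa:=\frac{p\alpha}N=1-\alpha\beta(p-1).
\end{equation}
The two estimates we prove are $\Delta_pF_\beta(\varrho)\ge-\alpha/t$ and, for $0<t_1<t_2$ and all $x,y$,
\begin{equation}\label{eq:H}
F_\beta\big(t_1^\alpha\varrho(t_1,x)\big)\le F_\beta\big(t_2^\alpha\varrho(t_2,y)\big)
+\frac{\sfd^q(x,y)}{q\,\big(\frac N\alpha(t_2^\kappa-t_1^\kappa)\big)^{q-1}} .
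\end{equation}
In $\R^N$ the Barenblatt solutions give equality in \eqref{eq:H} along the curves $t\mapsto t^{\alpha/N}x_0$ in their support, so the constants are optimal.

We prove \eqref{eq:H} first and then differentiate it. In smooth settings this order was followed, by means of multi-point maximum principles, by \textsc{Andrews--Hauer--Slegers} \cite{AHS} for \eqref{eq:DN} and by \textsc{Jeffres--Li} \cite{JL} for homogeneous equations. Such arguments evaluate second derivatives, or second order jets, at a point of maximum, and neither is available in our spaces. Our contribution is a substitute for that step. It draws on the derivation of Laplacian bounds from optimal transport by \textsc{Gigli} \cite{Gigli}, on their propagation by the Hopf--Lax semigroup (see \cite{GMS}), and on the doubling of variables in Wasserstein space with an entropy penalization, as in \textsc{Feng--Katsoulakis} \cite{FK}.

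The paper begins in Section~\ref{sec:heu} with the formal computation. The rest is divided into two parts.

\bigskip\centerline{\bf Part I}\smallskip

Section~\ref{sec:prel} fixes the setting. In Section~\ref{sec:lap} we bound the $p$-Laplacian of a Kantorovich potential by the Jacobian of the transport. Section~\ref{sec:soft} replaces $\sup_{x,y}\{u(x)-v(y)-\sfc(x,y)\}$ by the value of a convex minimization problem. The densities produced by this problem are exponentials of $u$ and $v$ minus Kantorovich potentials, so they can be used as test functions in the equation. Monotonicity of the $p$-Laplacian then compares the solution with the potentials (Proposition~\ref{prop:der}).

\bigskip\centerline{\bf Part II}\smallskip

Section~\ref{sec:max} contains the maximum principle, Theorem~\ref{thm:max}, which holds for an arbitrary increasing nonlinearity. In Section~\ref{sec:DN} we deduce both estimates for \eqref{eq:DN} (Theorem~\ref{thm:DN}). There the solution is assumed to be uniformly continuous and bounded away from $0$ and $\infty$, with a one-sided Lipschitz condition at $t=0$ if $\beta<0$. Section~\ref{sec:RCD} removes these assumptions for $p=2$ in $\RCD(0,N)$ spaces. Theorem~\ref{thm:RCD}, our main result, gives \eqref{eq:AB} and \eqref{eq:H} for all bounded, integrable, nonnegative initial data. Corollary~\ref{cor:smooth} gives the sharp smoothing effect. We do not treat negative curvature bounds or branching spaces.

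\section{The two-time maximum principle: a formal argument}\label{sec:heu}

This section only explains the strategy, apart from the change of variables \eqref{eq:change}, which is also valid for weak solutions. If $\varrho$ solves \eqref{eq:DN}, set
\begin{equation}\label{eq:change}
s:=t^\kappa/\kappa,\qquad R:=t^\alpha\varrho,\qquad U:=F_\beta(R).
\end{equation}
Since $\nabla U=t^{\alpha\beta}\nabla F_\beta(\varrho)$, $\dd s=t^{\kappa-1}\dd t$ and $\alpha/\kappa=N/p$, we find
\begin{equation}\label{eq:R}
\partial_sR=\dive\big(R\,|\nabla U|^{p-2}\nabla U\big)+\frac N{ps}\,R .
\end{equation}
With $a:=RF_\beta'(R)>0$, this reads $\partial_sU=a\big(\Delta_pU+\frac N{ps}\big)+|\nabla U|^p$. Put
\begin{equation}\label{eq:cost}
\sfc_h(x,y):=\frac{\sfd^q(x,y)}{q\,h^{q-1}},\qquad h:=p(s_2-s_1),\qquad\lambda:=s_2/s_1 .
\end{equation}
Then \eqref{eq:H} says that $U(s_1,x)-U(s_2,y)\le\sfc_h(x,y)$.

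Suppose that $U(s_1,x)-U(s_2,y)-\sfc_h(x,y)-\delta(s_1+s_2)$ has an interior maximum, with $\delta>0$. There $|\nabla U|^p=(\sfd/h)^q$ at both points, and the first order conditions in $s_1,s_2$ give
\[
h\,\Delta_pU(s_1,x)>N(1-\lambda),\qquad h\,\Delta_pU(s_2,y)<N(\lambda^{-1}-1).
\]
The curvature-dimension condition provides a number $j>0$, the $N$-th root of a Jacobian, such that
\[
h\,\Delta_pU(s_1,x)\le N(1-j),\qquad h\,\Delta_pU(s_2,y)\ge N(j^{-1}-1).
\]
Hence $j<\lambda$ and $j>\lambda$, a contradiction. Note that $a$ played no role because the two times were varied separately. In the weak setting all these inequalities will be averaged over pairs $(x,y)$, and we shall have to make $a$ almost constant on the pairs that matter.

\part{Transport potentials and soft maxima}

\section{Preliminaries}\label{sec:prel}

\subsection{The metric measure setting}

Throughout, $N\in(1,\infty)$ and $(X,\sfd,\mm)$ is a $\CD(0,N)$ space in the sense of \cite{Sturm2}, with $\mm$ of full support. It is proper and geodesic, and $r\mapsto r^{-N}\mm(B_r(x))$ is nonincreasing. We also assume the pointwise form of the curvature condition for the cost $\sfd^q$.

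\begin{definition}[The Jacobian inequality]\label{def:J}
We say that $(\mathrm J_q)$ holds if the following is true. Let $\ppi$ be a $\sfd^q$-optimal coupling of two compactly supported measures $f_0\mm$, $f_1\mm$ of equal finite mass. Then $\ppi$ is the law of the endpoints of a measure $\Pi$ on constant speed geodesics $\gamma:[0,1]\to X$, whose marginals at times $r\in(0,1)$ have densities $f_r$ satisfying
\begin{equation}\label{eq:J}
f_r(\gamma_r)^{-1/N}\ge(1-r)f_0(\gamma_0)^{-1/N}+rf_1(\gamma_1)^{-1/N}
\quad\text{for $\Pi$-a.e.\ }\gamma .
\end{equation}
\end{definition}

Condition $(\mathrm J_2)$ holds in every non-branching $\CD(0,N)$ space, by \cite[Prop.~4.2]{Sturm2} and the uniqueness of optimal plans \cite{CM}. In particular it holds in $\RCD(0,N)$ spaces, which are non-branching \cite{Deng}. For every $q$, condition $(\mathrm J_q)$ holds in non-branching $\CD(0,N)$ spaces of finite measure \cite{ACCMS}, and in complete weighted Riemannian or reversible Finsler manifolds with $\mathrm{Ric}_N\ge0$ \cite{Kell}. From now on $(\mathrm J_q)$ is in force.

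The space is doubling and supports a $(1,1)$-Poincar\'e inequality \cite{Rajala}, so \textsc{Cheeger}'s calculus \cite{Cheeger} applies. There is a measurable cotangent bundle with finite-dimensional normed fibres. Functions $f\in W^{1,p}_{\rm loc}$ have a differential $\dd f$, which obeys the Leibniz and chain rules, and $|\dd f|$ is the minimal weak upper gradient $|\rmD f|$. Lipschitz functions are dense in $W^{1,p}$. For a Lipschitz function, $|\rmD f|$ equals the local Lipschitz constant a.e. It then also equals the ascending and descending slopes a.e., because these are upper gradients \cite{AGS1}.

On each fibre we set $H(\omega):=|\omega|^p/p$. A vector $\xi$ belongs to the subdifferential $\partial H(\omega)$ if and only if $|\xi|=|\omega|^{p-1}$ and $\la\xi,\omega\ra=|\omega|^p$. We write
\[
\rmD^+\eta(\nabla\varphi):=\lim_{\delta\downarrow0}\frac{H(\dd\varphi+\delta\,\dd\eta)-H(\dd\varphi)}\delta
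=\max_{\zeta\in\partial H(\dd\varphi)}\la\zeta,\dd\eta\ra .
\]
In $\RCD$ spaces $\partial H(\dd\varphi)=\{|\rmD\varphi|^{p-2}\nabla\varphi\}$.

\subsection{The Hopf--Lax semigroup}

For $\psi\in\mathrm C_b(X)$ and $h>0$ let $\sfQ_h\psi(x):=\min_y\{\psi(y)+\sfc_h(x,y)\}$. Since $X$ is geodesic, $\sfQ_h\sfQ_{h'}=\sfQ_{h+h'}$. The distance from $x$ to any minimizer, and the Lipschitz constants of $\sfQ_h\psi$ in $x$ and $h$, are bounded in terms of $\sup|\psi|$, locally uniformly in $h>0$. We recall the proof of the following known facts.

\begin{lemma}[Slopes of Hopf--Lax functions]\label{le:HL}
Let $\varphi=\sfQ_h\psi$. For $\mm$-a.e.\ $x$, every minimizer $y$ and every geodesic $\gamma$ from $x$ to $y$ satisfy, with $w:=\sfd(x,y)/h$,
\begin{equation}\label{eq:HL}
\liminf_{r\downarrow0}\frac{\varphi(x)-\varphi(\gamma_r)}r\ge hw^q,\qquad
|\rmD\varphi|^p(x)=w^q,\qquad
\partial_h\sfQ_h\psi(x)=-\frac{w^q}p .
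\end{equation}
\end{lemma}

\begin{proof}
We have $\varphi\le\psi(y)+\sfc_h(\cdot,y)$, with equality at $x$. Evaluating at $\gamma_r$ gives the first inequality, so the descending slope of $\varphi$ at $x$ is at least $w^{q-1}$. The same bound shows that the ascending slope is at most $w^{q-1}$. This proves the second formula. In particular, for a.e.\ $x$ the number $w$ does not depend on the minimizer. Minimizers for $h'\to h$ accumulate at minimizers for $h$, and $\partial_h\sfc_h=-w^q/p$. The third formula follows.
\end{proof}

\subsection{Weak solutions}\label{sec:weak}

Let $F\in\mathrm C^2((0,\infty))$ with $F'>0$, and let $k$ be continuous on an open interval $I$. Consider a continuous function $R$ on $I\times X$ which, on compact subintervals, takes values in a compact subset of $(0,\infty)$. We call $R$ a \emph{weak solution} of
\begin{equation}\label{eq:weak}
\partial_sR=\dive(R\,\xi)+kR,\qquad\xi\in\partial H(\dd F(R)),
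\end{equation}
if $R\in L^p_{\rm loc}(I;W^{1,p}_{\rm loc})$, the field $\xi$ is a measurable selection, and
\[
\iint\big(R\,\partial_s\eta-R\la\xi,\dd\eta\ra+kR\eta\big)\,\dd\mm\,\dd s=0
\]
for all Lipschitz $\eta$ with compact support in $I\times X$. Equation \eqref{eq:DN} is the case $F=F_\beta$, $k=0$.

By the usual Steklov averaging, if $G\in\mathrm C^2((0,\infty))$ and $\chi$ is Lipschitz with compact support in $X$, then $s\mapsto\int G(R)\chi\,\dd\mm$ is locally absolutely continuous and
\begin{equation}\label{eq:chain}
\frac{\dd}{\dd s}\int G(R)\chi\,\dd\mm=\int\Big(-R\big\la\xi,\dd(G'(R)\chi)\big\ra+kRG'(R)\chi\Big)\dd\mm .
\end{equation}
Take $G(r)=r^2$ and let $\chi$ be the $p$-th power of a cutoff function. Young's inequality gives $\int_J\int_{B_r}|\rmD R|^p\le C_J\,\mm(B_{2r})$ for $r\ge1$ and $J\Subset I$. As volumes grow polynomially, \eqref{eq:chain} extends to locally Lipschitz $\chi$ such that $\chi$ and $|\rmD\chi|$ decay exponentially.

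\section{The Laplacian of a Kantorovich potential}\label{sec:lap}

The next lemma is a weak form of the inequality $h\,\Delta_p\varphi\le N(1-j)$. Its proof follows the comparison of horizontal and vertical derivatives in \cite{AGS1,Gigli}.

\begin{lemma}[Laplacian and Jacobian]\label{le:lap}
Let $\psi\in\mathrm C_b(X)$ and $\varphi=\sfQ_h\psi$. Let $\ppi$ be a finite measure concentrated on $\{\varphi(x)-\psi(y)=\sfc_h(x,y)\}$, with marginals $f\mm$ and $g\mm$, where $f,g$ are continuous and positive. Set $j(x,y):=(f(x)/g(y))^{1/N}$. Then
\begin{equation}\label{eq:lap}
\int\rmD^+\eta(\nabla\varphi)\,\dd\mm\ge\frac Nh\int(j-1)\,\frac{\eta(x)}{f(x)}\,\dd\ppi(x,y)
\end{equation}
for every nonnegative $\eta\in W^{1,p}_{\rm loc}$ with $\eta,|\rmD\eta|\in L^1(\mm)$.
\end{lemma}

\begin{proof}
Suppose first that $\eta$ is Lipschitz with compact support. There is $D$ such that $\sfd(x,y)\le D$ for $\ppi$-a.e.\ $(x,y)$. Restrict $\ppi$ to $B\times X$, where the closed ball $B$ contains the $D$-neighbourhood of the support of $\eta$. The restriction is optimal, and its marginals have densities $f_0=f1_B$ and $f_1\le g$. Let $\Pi$ be given by $(\mathrm J_q)$. By \eqref{eq:J} and Bernoulli's inequality,
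\[
\int\frac{\eta(\gamma_0)}{f(\gamma_0)}\,\dd\Pi=\int\eta\,\dd\mm\ge\int\frac{\eta(\gamma_r)}{f_r(\gamma_r)}\,\dd\Pi
\ge\int\frac{\eta(\gamma_r)}{f(\gamma_0)}\big(1+Nr(j-1)\big)\,\dd\Pi .
\]
The measure $\Pi/f(\gamma_0)$ is finite and the difference quotients of $\eta$ are bounded. Fatou's lemma therefore gives
\begin{equation}\label{eq:lap1}
\int\limsup_{r\downarrow0}\frac{\eta(\gamma_0)-\eta(\gamma_r)}r\,\frac{\dd\Pi}{f(\gamma_0)}
\ge N\int(j-1)\frac{\eta(x)}{f(x)}\,\dd\ppi .
\end{equation}
Let $\delta>0$ be rational and $w:=\sfd(\gamma_0,\gamma_1)/h$. For $\Pi$-a.e.\ $\gamma$, Young's inequality and \eqref{eq:HL} yield
\begin{align*}
\limsup_{r\downarrow0}\frac{(\varphi+\delta\eta)(\gamma_0)-(\varphi+\delta\eta)(\gamma_r)}r
&\le h\big(H(\dd\varphi+\delta\,\dd\eta)(\gamma_0)+w^q/q\big),\\
\liminf_{r\downarrow0}\frac{\varphi(\gamma_0)-\varphi(\gamma_r)}r
&\ge h\big(H(\dd\varphi)(\gamma_0)+w^q/q\big).
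\end{align*}
Subtract, divide by $\delta$ and let $\delta\downarrow0$. The $\limsup$ in \eqref{eq:lap1} is then at most $h\,\rmD^+\eta(\nabla\varphi)(\gamma_0)$, which proves \eqref{eq:lap}.

A general $\eta$ is the limit of nonnegative, compactly supported Lipschitz functions $\eta_i$, with $\eta_i\to\eta$ a.e.\ and in $L^1$, and $|\rmD(\eta_i-\eta)|\to0$ in $L^1$. The left side of \eqref{eq:lap} converges because $|\rmD\varphi|$ is bounded. On the right we apply Fatou's lemma to the term containing $j$.
\end{proof}

\section{A soft maximum and its derivative}\label{sec:soft}

In this section and the next, $0<s_0<S$ and the following hypothesis holds.

\smallskip\noindent
{\bf (R)} \emph{$R$ is uniformly continuous on $[s_0,S]\times X$, takes values in a compact subset of $(0,\infty)$, and is a weak solution of \eqref{eq:weak} on $(s_0,S)$ with $k(s)=N/(ps)$.}

\smallskip
We write $U:=F(R)$ and $a:=RF'(R)$, and we also regard $a$ as a $\mathrm C^1$ function of $U$. Fix a compact set $\mathcal K\subset\{s_0<s_1<s_2\le S\}$, a number $b\in(0,1/2]$, and $\mathrm C^2$ functions $\Phi_1,\Phi_2$ such that
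\begin{equation}\label{eq:Phi}
|\Phi_i(r)-r|+|\Phi_i'(r)-1|+|\Phi_i''(r)|\le b\qquad\text{for }\inf U\le r\le\sup U .
\end{equation}
Constants $C$ depend only on $p,N,F,\mathcal K$ and the bounds on $R$. For $\mathbf s=(s_1,s_2)$ we use $h,\lambda$ as in \eqref{eq:cost} and set
\[
u:=\Phi_1(U(s_1,\cdot)),\qquad v:=\Phi_2(U(s_2,\cdot)),\qquad
M(\mathbf s):=\sup_{x,y}\{u(x)-v(y)-\sfc_h(x,y)\}.
\]
Fix $x_0\in X$. For $\eps\in(0,1)$ let $V:=\eps\,\sfd(\cdot,x_0)$ and $\nn:=\rme^{-V}\mm$, so that $\nn(X)=O(\eps^{-N})$. Define
\begin{equation}\label{eq:Z}
Z_\eps(\mathbf s):=\inf\int\Big(\rme^{(u-\varphi)/\eps}+\rme^{(\psi-v)/\eps}\Big)\dd\nn,\qquad
W_\eps:=2\eps\log Z_\eps ,
\end{equation}
where the infimum is over $\varphi,\psi\in\mathrm C_b(X)$ with $\varphi(x)-\psi(y)\le\sfc_h(x,y)$ for all $x,y$. Problems of this form are dual to the entropy-transport problems of \cite{LMS}.

\begin{lemma}[Properties of the soft maximum]\label{le:soft}
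Let $\mathbf s\in\mathcal K$.
\begin{enumerate}
\item[(a)] There is a minimizing pair with $|\varphi|,|\psi|\le C$, $\varphi=\sfQ_h\psi$ and $-\psi=\sfQ_h(-\varphi)$. The functions
\[
f:=\rme^{(u-\varphi)/\eps-V},\qquad g:=\rme^{(\psi-v)/\eps-V}
\]
both have integral $Z_\eps/2$. The measures $f\mm$ and $g\mm$ have a coupling $\ppi$ concentrated on $\{\varphi(x)-\psi(y)=\sfc_h(x,y)\}$.
\item[(b)] $W_\eps$ is continuous on $\mathcal K$. As $\eps\downarrow0$ we have $W_\eps\to M$ pointwise, and $W_\eps\le M+o(1)$ uniformly.
\item[(c)] For $r>0$, the probability $\hat\ppi:=2\ppi/Z_\eps$ satisfies
\[
\hat\ppi\big(\{u(x)-v(y)-\sfc_h(x,y)<W_\eps-r\}\big)\le4\,\nn(X)\,\rme^{-r/(2\eps)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $L$ bound $|u|$ and $|v|$. Truncating both functions at $\pm L$ preserves the constraint. It does not increase the integrand, because $\varphi\le\psi$ and $l\mapsto\rme^{(u-l)/\eps}+\rme^{(l-v)/\eps}$ is convex with minimum at $(u+v)/2$. Next we may replace $\varphi$ by $\sfQ_h\psi$ and then $\psi$ by $-\sfQ_h(-\varphi)$. The resulting pairs are bounded by $L$, equi-Lipschitz, and satisfy both conjugacy relations. The Arzel\`a--Ascoli theorem gives a minimizer.

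By first variation, $(\varphi,\psi)$ maximizes $\int\varphi'f\,\dd\mm-\int\psi'g\,\dd\mm$ among admissible pairs $(\varphi',\psi')$. Adding the same constant to both functions shows that the masses are equal. Kantorovich duality \cite[Thm.~5.10]{Villani} provides $\ppi$.

(b) Continuity follows by using $(\sfQ_{h'}\psi,\psi)$ as a competitor at nearby points. The pair $(u-M/2,\,v+M/2)$ is admissible, so $W_\eps\le M+2\eps\log(2\nn(X))$. Conversely, fix $x,y$ and $r>0$. By equicontinuity there are balls around $x$ and $y$, independent of $\eps$, on which $u-\varphi$ and $\psi-v$ oscillate by at most $r$. Their $\nn$-measures are at least some $c>0$. The arithmetic-geometric mean inequality and the constraint give
\[
Z_\eps\ge2c\exp\Big(\frac{u(x)-v(y)-\sfc_h(x,y)-2r}{2\eps}\Big).
\]
Hence $\liminf W_\eps\ge M$.

(c) For $\ppi$-a.e.\ $(x,y)$ we have $u(x)-v(y)-\sfc_h=(u-\varphi)(x)+(\psi-v)(y)$. The $f\mm$-measure of $\{u-\varphi<(W_\eps-r)/2\}$ is at most $\nn(X)Z_\eps\rme^{-r/(2\eps)}$, and the same holds for $g\mm$ and $\psi-v$.
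\end{proof}

\begin{proposition}[Derivative of the soft maximum]\label{prop:der}
There is a function $\omega$, independent of $b$ and with $\omega(\eps)\to0$ as $\eps\downarrow0$, such that for $\mathbf s\in\mathcal K$ with $s_2<S$ and $\theta\in[0,\infty)^2$,
\begin{multline}\label{eq:der}
\limsup_{\tau\downarrow0}\frac{W_\eps(\mathbf s+\tau\theta)-W_\eps(\mathbf s)}\tau\\
\le\frac Nh\int\Big(\sqrt{\theta_1\lambda\,a(s_1,x)}-\sqrt{\theta_2\lambda^{-1}a(s_2,y)}\Big)^2\dd\hat\ppi
+(\theta_1+\theta_2)\big(Cb+\omega(\eps)\big).
\end{multline}
\end{proposition}

\begin{proof}
Let $\varphi,\psi,f,g,\ppi$ be as in Lemma~\ref{le:soft}(a) at the point $\mathbf s$. They stay fixed during the proof. Put $w:=\sfd(x,y)/h$ and $j:=(f(x)/g(y))^{1/N}$. Then $w\le C$ and $|\rmD\varphi|^p(x)=|\rmD\psi|^p(y)=w^q$ for $\ppi$-a.e.\ $(x,y)$.

\smallskip\noindent
\emph{Step 1: testing the equation.} For $s$ near $s_1$ let $u_s:=\Phi_1(U(s,\cdot))$ and $f_s:=\rme^{(u_s-\varphi)/\eps-V}$. Write $\Phi'=\Phi_1'(U)$ and
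\[
\hat\xi:=(\Phi')^{p-1}\xi\in\partial H(\dd u_s),\qquad
\hat a:=a\,(\Phi')^{2-p},\qquad
\ell:=\frac{\dd}{\dd R}\big(R\,(\Phi')^{1-p}\big).
\]
By \eqref{eq:Phi}, $|\hat a-a|+|\ell-1|\le Cb$. Moreover $\hat a\ge1/C$, and $\hat a$ is a function of $u_s$ whose derivative $\hat a'$ is bounded by $C$. Set $\eta:=\hat af_s$. Formula \eqref{eq:chain} and the Leibniz rule give, for a.e.\ $s$,
\begin{equation}\label{eq:st1}
\eps\frac{\dd}{\dd s}\int f_s\,\dd\mm
=\int\Big(-\la\hat\xi,\dd\eta\ra+\ell\,|\rmD u_s|^pf_s+k\,a\,\Phi'f_s\Big)\dd\mm .
\end{equation}

\noindent
\emph{Step 2: comparison with the potential.} Work at a fixed point of $X$. Choose $\zeta\in\partial H(\dd\varphi)$ with $\la\zeta,\dd\eta\ra=\rmD^+\eta(\nabla\varphi)$. Let $A:=|\rmD u_s|$, $B:=|\rmD\varphi|\le C$, and
\[
\Gamma:=\la\hat\xi-\zeta,\dd u_s-\dd\varphi\ra\ge(A^{p-1}-B^{p-1})(A-B)\ge0 .
\]
We have
\[
A^p-AB^{p-1}\le\la\hat\xi-\zeta,\dd u_s\ra=\Gamma+\la\hat\xi,\dd\varphi\ra-B^p\le\Gamma+A^{p-1}B-B^p
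\]
and
\[
\dd\eta=f_s\Big(\frac{\hat a}\eps(\dd u_s-\dd\varphi)+\hat a'\,\dd u_s-\hat a\,\dd V\Big),\qquad|\dd V|\le\eps .
\]
It follows that $-\la\hat\xi,\dd\eta\ra+\ell A^pf_s\le-\rmD^+\eta(\nabla\varphi)+(\ell B^p+E)f_s$, where
\[
E:=\Big(C-\frac1{C\eps}\Big)\Gamma
+C\Big((A+B)|A^{p-1}-B^{p-1}|+|A^p-B^p|+\eps(A^{p-1}+B^{p-1})\Big).
\]
Given $r>0$, on the region $|A-B|\ge r$, $B\le C$ we have $\Gamma\ge c_r(1+A^p)$ with $c_r>0$. There $E\le0$ for small $\eps$. On the region $|A-B|<r$ the last bracket is small with $r$ and $\eps$. Hence $E\le\omega(\eps)$ for a function $\omega$ as in the statement.

\smallskip\noindent
\emph{Step 3: the two time derivatives.} For a.e.\ $s$, Lemma~\ref{le:lap} applies to $\eta$ by the energy bound of Section~\ref{sec:weak}. With Steps 1 and 2 it gives
\[
\eps\frac{\dd}{\dd s}\int f_s\,\dd\mm
\le\int\Big(k\,a\,\Phi'+\frac Nh\hat a\,(1-j)+\ell\,w^q+\omega(\eps)\Big)\frac{f_s}f\,\dd\ppi ,
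\]
where the coefficients are evaluated at $(s,x)$. As $s\downarrow s_1$, they converge uniformly and $f_s/f\to1$ uniformly. The integrand is bounded above, so Fatou's lemma applies. Note that $k(s_1)+N/h=N\lambda/h$. With $a_1:=a(s_1,x)$ we obtain the following bound for the upper right Dini derivative at $s_1$:
\begin{equation}\label{eq:d1}
\eps\frac{\dd^+}{\dd s}\int f_s\,\dd\mm
\le\int\Big(\frac Nha_1\big(\lambda-(1-Cb)j\big)+w^q+Cb+\omega(\eps)\Big)\dd\ppi .
\end{equation}

Now let $v_s:=\Phi_2(U(s,\cdot))$ and $g_s:=\rme^{(\psi-v_s)/\eps-V}$, and define $\hat\xi,\hat a,\ell$ by means of $\Phi_2$. The analogue of \eqref{eq:st1} is
\[
\eps\frac{\dd}{\dd s}\int g_s\,\dd\mm
=\int\Big(-\la-\hat\xi,\dd(\hat ag_s)\ra-\ell\,|\rmD v_s|^pg_s-k\,a\,\Phi_2'g_s\Big)\dd\mm .
\]
Step 2 applies to $(-v_s,-\psi,-\hat\xi,-\ell)$ in place of $(u_s,\varphi,\hat\xi,\ell)$. Lemma~\ref{le:lap} applies to $-\psi=\sfQ_h(-\varphi)$ and the reversed plan, with $1/j$ in place of $j$. Since $N/h-k(s_2)=N/(h\lambda)$, we get at $s_2$, with $a_2:=a(s_2,y)$,
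\begin{equation}\label{eq:d2}
\eps\frac{\dd^+}{\dd s}\int g_s\,\dd\mm
\le\int\Big(\frac Nha_2\big(\lambda^{-1}-(1-Cb)j^{-1}\big)-w^q+Cb+\omega(\eps)\Big)\dd\ppi .
\end{equation}

\noindent
\emph{Step 4: conclusion.} At $\mathbf s+\tau\theta$ use the competitor $(\sfQ_{h'}\psi,\psi)$, where $h'=h+p\tau(\theta_2-\theta_1)$. By \eqref{eq:HL} and dominated convergence, replacing $\varphi$ by $\sfQ_{h'}\psi$ changes $\eps$ times the integral in \eqref{eq:Z} by
\[
\tau(\theta_2-\theta_1)\int w^q\,\dd\ppi+o(\tau).
\]
Add $\tau\theta_1$ times \eqref{eq:d1} and $\tau\theta_2$ times \eqref{eq:d2}. The terms in $w^q$ cancel. The Jacobian is eliminated by
\[
\theta_1a_1j+\theta_2a_2j^{-1}\ge2\sqrt{\theta_1\theta_2a_1a_2}.
\]
Dividing by $\tau Z_\eps/2$ gives \eqref{eq:der}.
\end{proof}

\part{Harnack inequalities}

\section{The two-time maximum principle}\label{sec:max}

\begin{theorem}[Maximum principle]\label{thm:max}
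Assume {\rm (R)} and let
\[
e:=\sup\big\{U(s_0,x)-U(s,y)-\sfc_{p(s-s_0)}(x,y):\ s_0<s\le S,\ x,y\in X\big\}.
\]
Then, for all $s_0\le s_1<s_2\le S$ and $x,y\in X$,
\[
U(s_1,x)-U(s_2,y)-\sfc_{p(s_2-s_1)}(x,y)\le\max\{e,0\}.
\]
\end{theorem}

\begin{proof}
If not, for some $\delta>0$ the function
\[
\Psi:=U(s_1,x)-U(s_2,y)-\sfc_{p(s_2-s_1)}(x,y)-\delta(s_1+s_2)
\]
has supremum $\Lambda>\max\{e,0\}$. Along a maximizing sequence we may assume that
\[
(s_1,s_2)\to\boldsymbol\sigma=(\sigma_1,\sigma_2),\qquad U(s_1,x)\to U_1,\qquad U(s_2,y)\to U_2 .
\]
The cost stays bounded along this sequence. If $\sigma_1=\sigma_2$, then $\sfd(x,y)\to0$, and uniform continuity gives $\Lambda\le0$. If $s_0=\sigma_1<\sigma_2$, it gives $\Lambda\le e$. Hence $s_0<\sigma_1<\sigma_2$. Set
\[
\lambda_0:=\frac{\sigma_2}{\sigma_1},\qquad
\theta_1:=\frac1{\lambda_0\,a(U_1)},\qquad
\theta_2:=\frac{\lambda_0}{a(U_2)},\qquad
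\vartheta:=\frac{\delta(\theta_1+\theta_2)}2 .
\]
The integrand in \eqref{eq:der} is a continuous function of $(\lambda,U(s_1,x),U(s_2,y))$, and it vanishes at $(\lambda_0,U_1,U_2)$.

Let $\mathcal K$ be a short segment with direction $\theta$ that ends at $\boldsymbol\sigma$. Choose $b$ so that $(\theta_1+\theta_2)Cb\le\vartheta/4$ in \eqref{eq:der}. Then choose $b'>0$ so that \eqref{eq:Phi} holds for
\[
\Phi_1(r):=r-b'(r-U_1)^2,\qquad\Phi_2(r):=r+b'(r-U_2)^2 .
\]
For small $\tau_0>0$ consider
\[
\mathbf s(\tau):=\boldsymbol\sigma-(\tau_0-\tau)\theta,\qquad
Y_\eps(\tau):=W_\eps(\mathbf s(\tau))-\delta\big(s_1(\tau)+s_2(\tau)\big),\qquad0\le\tau\le\tau_0 .
\]
We have $M(\mathbf s)-\delta(s_1+s_2)\le\Lambda$ on $\mathcal K$. Equality holds at $\boldsymbol\sigma$, by the choice of $U_1,U_2$ and uniform continuity. Lemma~\ref{le:soft}(b) then gives
\begin{equation}\label{eq:Y}
\lim_{\eps\downarrow0}Y_\eps(\tau_0)=\Lambda,\qquad\limsup_{\eps\downarrow0}Y_\eps(0)\le\Lambda .
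\end{equation}

Let $r>0$ and suppose that $Y_\eps(\tau)\ge\Lambda-r$. By Lemma~\ref{le:soft}(c), outside a set whose $\hat\ppi$-measure tends to $0$ with $\eps$, uniformly in $\tau$, we have
\[
\Psi-b'\big(U(s_1,x)-U_1\big)^2-b'\big(U(s_2,y)-U_2\big)^2\ge\Lambda-2r .
\]
As $\Psi\le\Lambda$, the sum of the two squares is at most $2r/b'$ there. We can therefore fix $\tau_0$, and then $r<\vartheta\tau_0/2$, so that for all small $\eps$ the first term on the right of \eqref{eq:der} is at most $\vartheta/2$ at every such $\tau$. For small $\eps$, Proposition~\ref{prop:der} now yields
\[
\frac{\dd^+}{\dd\tau}Y_\eps(\tau)\le-\vartheta\qquad\text{whenever $\tau<\tau_0$ and }Y_\eps(\tau)\ge\Lambda-r .
\]
Thus the continuous function $Y_\eps$ cannot cross the level $\Lambda-r$ upwards. Since $Y_\eps(\tau_0)>\Lambda-r$ for small $\eps$, it stays above this level on $[0,\tau_0]$. Consequently $Y_\eps(0)\ge\Lambda-r+\vartheta\tau_0>\Lambda+\vartheta\tau_0/2$, which contradicts \eqref{eq:Y}.
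\end{proof}

\begin{proposition}[From Harnack to Laplacian bounds]\label{prop:diff}
Assume {\rm (R)}, and suppose that $U(s_1,x)-U(s_2,y)\le\sfc_{p(s_2-s_1)}(x,y)$ for all $s_1<s_2$ and $x,y$. Then
\[
\iint\la\xi,\dd\eta\ra\,\dd\mm\,\dd s\le\iint\frac N{ps}\,\eta\,\dd\mm\,\dd s
\]
for every nonnegative Lipschitz $\eta$ with compact support in $(s_0,S)\times X$.
\end{proposition}

\begin{proof}
Let $U^\delta(s):=-\sfQ_\delta(-U(s))$. The assumption and the semigroup property give
\[
U^\delta(s+\tau)\ge-\sfQ_{\delta+p\tau}(-U(s))\ge U^\delta(s).
\]
By \eqref{eq:HL} and Fatou's lemma, $-\iint U^\delta\partial_s\eta\ge\iint\eta\,|\rmD U^\delta|^p$. As $\delta\downarrow0$, $U^\delta\to U$ uniformly, and lower semicontinuity of the energy gives the same inequality for $U$. On the other hand, \eqref{eq:chain} with $G=F$ yields
\[
-\iint U\partial_s\eta=\iint\Big(-\la\xi,\dd(a\eta)\ra+\eta\,|\rmD U|^p+ka\eta\Big).
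\]
Hence $\iint\la\xi,\dd(a\eta)\ra\le\iint ka\eta$. By density this extends to bounded nonnegative $\eta\in L^p(s_0,S;W^{1,p})$ with compact support. We conclude by replacing $\eta$ with $\eta/a$.
\end{proof}

\section{Doubly nonlinear equations}\label{sec:DN}

\begin{theorem}[Sharp estimates for positive solutions]\label{thm:DN}
Let $(X,\sfd,\mm)$ be a $\CD(0,N)$ space satisfying $(\mathrm J_q)$, and let $p+N\beta(p-1)>0$. Let $\varrho$ be a weak solution of \eqref{eq:DN} on $(0,T)$ which is uniformly continuous on $[0,T]\times X$ and bounded away from $0$ and $\infty$. If $\beta<0$, assume also that for some $L$
\begin{equation}\label{eq:init}
\varrho(0,x)-\varrho(t,y)\le L\big(t+\sfd(x,y)\big)\qquad\text{for all }t,x,y .
\end{equation}
Then \eqref{eq:H} holds for $0<t_1<t_2\le T$ and all $x,y\in X$. Moreover $\Delta_pF_\beta(\varrho)\ge-\alpha/t$, in the sense that the field $\xi\in\partial H(\dd F_\beta(\varrho))$ in the equation satisfies
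\begin{equation}\label{eq:ABp}
\iint\la\xi,\dd\eta\ra\,\dd\mm\,\dd t\le\iint\frac\alpha t\,\eta\,\dd\mm\,\dd t
\end{equation}
for all nonnegative Lipschitz $\eta$ with compact support in $(0,T)\times X$.
\end{theorem}

\begin{proof}
For $t_0\in(0,1)$ make the change of variables \eqref{eq:change} with $t+t_0$ in place of $t$. The resulting function $R$ satisfies (R), with $F=F_\beta$ and $s_0=t_0^\kappa/\kappa$. Let $e(t_0)$ be the number $e$ of Theorem~\ref{thm:max}. We claim that $\limsup_{t_0\downarrow0}e(t_0)\le0$.

Put $z:=t/t_0$ and $\tilde h:=pt_0\big((1+z)^\kappa-1\big)/\kappa$. Using $F_\beta(lr)-F_\beta(lr')=l^\beta\big(F_\beta(r)-F_\beta(r')\big)$ and \eqref{eq:const}, we find
\[
e(t_0)=t_0^{\alpha\beta}\sup_{t,x,y}\Big\{F_\beta(\varrho(0,x))-F_\beta\big((1+z)^\alpha\varrho(t,y)\big)-\sfc_{\tilde h}(x,y)\Big\}.
\]
The expression in braces is nonpositive unless $(1+z)^\alpha\le\sup\varrho/\inf\varrho$. For such $z$ we have $\tilde h\le Ct$, and the expression is at most
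\begin{equation}\label{eq:edge}
C\big(\varrho(0,x)-\varrho(t,y)\big)_+-c\,\frac t{t_0}-c\,\frac{\sfd^q(x,y)}{t^{q-1}},
\end{equation}
with $c,C>0$ independent of $t_0$. If \eqref{eq:edge} is positive, then $t\le Ct_0$ and $\sfd^q(x,y)\le Ct_0^{q-1}$. By uniform continuity, its supremum is therefore at most $o(1)$ as $t_0\downarrow0$. This proves the claim when $\beta\ge0$, since $t_0^{\alpha\beta}\le1$. When $\beta<0$, condition \eqref{eq:init} and Young's inequality bound \eqref{eq:edge} by $(C'-c/t_0)\,t$. Hence $e(t_0)\le0$ for small $t_0$.

Now apply Theorem~\ref{thm:max} and let $t_0\downarrow0$. Since $p/\kappa=N/\alpha$, this gives \eqref{eq:H}. Finally, apply Proposition~\ref{prop:diff} to \eqref{eq:change} on compact subintervals of $(0,T)$. The field in \eqref{eq:R} is $t^{1-\kappa}\xi$, and $\frac N{ps}\,\dd s=\frac\alpha t\,\dd t$. We obtain \eqref{eq:ABp}.
\end{proof}

\begin{remark}
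If $\beta\ge0$, it suffices that the hypotheses hold on $[t_*,T]\times X$ for every $t_*>0$. Indeed, we can take $t_*$ as the origin of time and let $t_*\downarrow0$.
\end{remark}

\section{Porous medium and fast diffusion in $\RCD(0,N)$ spaces}\label{sec:RCD}

From now on $X$ is an $\RCD(0,N)$ space, $p=q=2$, $m>(1-2/N)_+$ and $\beta=m-1$. Thus \eqref{eq:DN} is $\partial_t\varrho=\frac1m\Delta\varrho^m$. We extend $F_\beta$ to $0$ by its limit, which is $-\infty$ if $m\le1$. A \emph{test function} is a compactly supported Lipschitz function $\eta\in D(\Delta)$ with $\Delta\eta\in L^\infty$.

\subsection{Construction of the solution}

We use three known results.

\begin{enumerate}
\item[(E1)] \cite[Thm.~3.4]{AMS} Let $P\in\mathrm C^1(\R)$, with $P(0)=0$ and $P'$ bounded between two positive constants. For $z_0\in L^2$, the problem $\partial_tz=\Delta P(z)$, $z(0)=z_0$ has a unique variational solution $z\in L^2(0,T;W^{1,2})$. The flow preserves bounds $0\le z\le L$, preserves mass, and contracts $L^1$ distances. If $z_0\in W^{1,2}$, then $\partial_tz$ and $\Delta P(z)$ belong to $L^2(0,T;L^2)$.
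\item[(E2)] \cite{Sturm3} Bounded weak solutions of $\partial_t\varrho=\dive(A\nabla\varrho)$, with $A(t,x)$ measurable and bounded between two positive constants, are H\"older continuous on $[t_*,T]\times X$ for $t_*>0$. The exponent and the constant depend only on $N$, $t_*$, $\sup|\varrho|$ and the bounds on $A$.
\item[(E3)] \cite{AGS2,AGMR} The heat flow $\mathsf P_t$ maps bounded functions to Lipschitz functions for $t>0$. Hence, if $w\in L^1\cap L^\infty$ and $0\le w\le L$, mollifying $t\mapsto\mathsf P_tw$ in time gives Lipschitz functions $w_i\in D(\Delta)$ with $0\le w_i\le L$, $\Delta w_i\in L^\infty$ and $w_i\to w$ in $L^1$.
\end{enumerate}

Let $0\le\varrho_0\in L^1\cap L^\infty$. As in the classical theory, we construct the solution by lifting the datum. For $\delta>0$ choose $P_\delta$ as in (E1), with
\[
P_\delta(z)=\frac{(z+\delta)^m-\delta^m}m\qquad\text{for }0\le z\le\|\varrho_0\|_\infty .
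\]
Let $z^\delta$ be the solution with datum $\varrho_0$. Then $\varrho^\delta:=\delta+z^\delta$ solves the equation with datum $\delta+\varrho_0$. It is continuous for $t>0$, by (E2).

\begin{lemma}[Comparison]\label{le:comp}
Let $P$ be an increasing bi-Lipschitz function. Let $z_1,z_2$ be bounded, with $\partial_tz_i\in L^2(0,T;L^2)+L^\infty$. Suppose that
\[
P(z_1)-P(z_2)=w-c(t),\qquad\partial_t(z_1-z_2)\le\Delta w,
\]
where $w\in L^2(0,T;D(\Delta))$ and $\inf c>0$. If $z_1\le z_2$ at $t=0$, then $z_1\le z_2$ for all $t$.
\end{lemma}

\begin{proof}
The function $\min\{i(w-c)_+,1\}$ belongs to $W^{1,2}$. It vanishes outside $\{w>\inf c\}$, a set of finite measure in $(0,T)\times X$. Multiply the inequality by this function and integrate over $(0,t)\times X$. The right side is nonpositive. Letting $i\to\infty$ gives $\int(z_1-z_2)_+(t)\,\dd\mm\le0$.
\end{proof}

If $\delta'<\delta$ and $\varrho_0\in W^{1,2}$, the lemma gives $\varrho^{\delta'}\le\varrho^\delta$. By $L^1$-contraction the same holds for all data. We define \emph{the solution with datum $\varrho_0$} by
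\[
\varrho(t,x):=\lim_{\delta\downarrow0}\varrho^\delta(t,x),\qquad t>0,\ x\in X .
\]
Fatou's lemma gives $\int\varrho(t)\,\dd\mm\le\int\varrho_0\,\dd\mm$. By dominated convergence, every test function $\eta$ satisfies
\begin{equation}\label{eq:vw}
\int\big(\varrho(t)-\varrho_0\big)\eta\,\dd\mm=\frac1m\int_0^t\!\!\int\varrho^m\Delta\eta\,\dd\mm\,\dd r .
\end{equation}

\subsection{The Aronson--B\'enilan estimate}

\begin{theorem}[Aronson--B\'enilan and Harnack inequalities]\label{thm:RCD}
Let $(X,\sfd,\mm)$ be an $\RCD(0,N)$ space and $m>(1-2/N)_+$. Let $\varrho$ be the solution with datum $0\le\varrho_0\in L^1\cap L^\infty$, $\varrho_0\not\equiv0$. Set $\alpha=N/(2+N(m-1))$ and $\kappa=2\alpha/N$. Then, for $0<t_1<t_2$ and all $x,y\in X$,
\begin{equation}\label{eq:H2}
F_{m-1}\big(t_1^\alpha\varrho(t_1,x)\big)\le F_{m-1}\big(t_2^\alpha\varrho(t_2,y)\big)
+\frac{\alpha\,\sfd^2(x,y)}{2N(t_2^\kappa-t_1^\kappa)} .
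\end{equation}
For every $t>0$ the pressure $F_{m-1}(\varrho(t))$ is locally bounded, and
\begin{equation}\label{eq:AB2}
\int F_{m-1}(\varrho(t))\,\Delta\eta\,\dd\mm\ge-\frac\alpha t\int\eta\,\dd\mm
\end{equation}
for every nonnegative test function $\eta$.
\end{theorem}

\begin{proof}
Fix $\delta>0$. Suppose first that $w_0:=P_\delta(\varrho_0)\in D(\Delta)$ is Lipschitz with $\Delta w_0\in L^\infty$. Let $L:=\|\Delta w_0\|_\infty\sup P_\delta'$. For $\delta'>0$, the functions $P_\delta^{-1}\big(w_0\pm(\delta'+Lt)\big)$ are a supersolution and a subsolution of $\partial_tz=\Delta P_\delta(z)$. Lemma~\ref{le:comp}, followed by $\delta'\downarrow0$, gives
\[
|P_\delta(z^\delta(t))-w_0|\le Lt .
\]
Hence $\varrho^\delta$ satisfies \eqref{eq:init}, with another constant. Together with (E2), the same bound shows that $\varrho^\delta$ is uniformly continuous on $[0,T]\times X$. Theorem~\ref{thm:DN} gives \eqref{eq:H2} for $\varrho^\delta$. After an integration by parts it also gives \eqref{eq:AB2} for a.e.\ $t$, hence for all $t>0$ by continuity.

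For a general $\varrho_0$, apply (E3) to $P_\delta(\varrho_0)$ and take $P_\delta^{-1}(w_i)$ as data. By (E1) and (E2), the corresponding solutions converge to $z^\delta$ locally uniformly for $t>0$. So \eqref{eq:H2} and \eqref{eq:AB2} hold for $\varrho^\delta$.

Letting $\delta\downarrow0$ gives \eqref{eq:H2} for $\varrho$. If $m>1$, the pressure is bounded. If $m\le1$, then \eqref{eq:vw} shows that $\varrho(t_1)\not\equiv0$ for all small $t_1$. By \eqref{eq:H2}, the pressure is then locally bounded below at every positive time. In both cases \eqref{eq:AB2} passes to the limit by dominated convergence.
\end{proof}

Let $F^{-1}$ denote the inverse of $F_{m-1}$, extended by $0$ on $(-\infty,-1/(m-1)]$ when $m>1$. Let $\omega_N:=\pi^{N/2}/\Gamma(1+N/2)$ and
\[
b_{m,N}:=N\omega_N\int_0^\infty F^{-1}\Big(-\frac{\alpha r^2}{2N}\Big)r^{N-1}\,\dd r .
\]
This integral is finite because $m>1-2/N$. For integer $N$ it is the mass of the Euclidean Barenblatt solution whose maximum is $t^{-\alpha}$.

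\begin{corollary}[Sharp smoothing]\label{cor:smooth}
In the setting of Theorem~\ref{thm:RCD}, suppose that
\[
\Theta:=\lim_{r\to\infty}\frac{\mm(B_r(x))}{\omega_Nr^N}>0 .
\]
Then
\[
\sup_X\varrho(t)\le t^{-\alpha}\Big(\frac{\|\varrho_0\|_{L^1}}{\Theta\,b_{m,N}}\Big)^{2\alpha/N}
\qquad\text{for every }t>0 .
\]
\end{corollary}

\begin{proof}
Let $R:=t^\alpha\varrho(t,x)>0$ and $t_2>t$. By \eqref{eq:H2},
\[
\varrho(t_2,y)\ge t_2^{-\alpha}\,R\,F^{-1}\Big(-\frac{\alpha R^{1-m}\,\sfd^2(x,y)}{2N(t_2^\kappa-t^\kappa)}\Big).
\]
The right side is a nonincreasing function of $\sfd(x,y)$, and $\mm(B_r(x))\ge\Theta\,\omega_Nr^N$ for all $r$. Integrating in $y$, we get
\[
\|\varrho_0\|_{L^1}\ge\Theta\,b_{m,N}\,R^{N/(2\alpha)}\,t_2^{-\alpha}(t_2^\kappa-t^\kappa)^{N/2}.
\]
Since $\kappa N/2=\alpha$, the claim follows as $t_2\to\infty$.
\end{proof}

The constant cannot be improved. In a convex cone of $\R^N$, the Barenblatt solution centred at the vertex and started at a time $t_0>0$ gives equality in the limit $t_0\downarrow0$.

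\end{document}
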